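\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\psh}{\operatorname{PSH}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Capa}{\operatorname{Cap}_\omega}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\FS}{\operatorname{FS}}
\newcommand{\DHm}{\operatorname{DH}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\db}{\bar\partial}

\begin{document}

\title[Quantization of transcendental classes]{Geometric quantization of transcendental classes on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
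\subjclass[2020]{32Q15, 32U15, 32A25, 53D50}

\begin{abstract}
In this paper, we quantize an arbitrary big $(1,1)$-class on a compact K\"ahler manifold, with no rationality assumption. We construct finite-dimensional spaces of sections which are holomorphic up to a superexponentially small error. Their dimensions, Bergman kernels and unit balls recover the volume, the plurisubharmonic envelopes and the Monge-Amp\`ere energy of the class. For a K\"ahler class, we also prove the convergence of Bergman geodesics and of the $L^p$ distances. As an application, geodesic triangles in any K\"ahler class satisfy Horn's inequalities.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Tian \cite{Tian} and Donaldson \cite{Don}, approximating K\"ahler metrics by Hermitian forms on the spaces $H^0(X,L^k)$ has been a basic method in complex geometry. Phong-Sturm \cite{PS} and Berndtsson \cite{Bern09} showed that geodesics of Hermitian forms converge to Mabuchi geodesics. Distances and relative spectra were treated by Chen-Sun \cite{CS}, Berndtsson \cite{Bern18} and Darvas-Lu-Rubinstein \cite{DLR}. For a big line bundle and weights of arbitrary curvature, Berman \cite{Ber} and Berman-Boucksom \cite{BB} proved that Bergman kernels and volumes of unit balls recover plurisubharmonic envelopes and their Monge-Amp\`ere energy.

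The limits in these theorems make sense in every big cohomology class on a compact K\"ahler manifold \cite{Bou,BEGZ,Dar}. The approximating objects need a holomorphic line bundle, and by Voisin's examples \cite{Voi} one cannot always obtain one by deforming the manifold. This leaves a natural problem: can a transcendental class be quantized?

An approach proposed by Demailly (see \cite{Dem10}) and developed by Laeng \cite{Lae} and Popovici \cite{Pop} uses smooth line bundles whose curvature has a small $(0,2)$-part, and replaces holomorphic sections by low eigenspaces of a Laplacian. Heat kernel asymptotics for such bundles appear in \cite{LMMQ}. This gives an analogue of Tian's theorem for one fixed K\"ahler metric. However, the eigenspaces depend on that metric, and their sections are holomorphic only up to a polynomially small error. A change of metric multiplies norms by $e^{Ck}$, so the estimates do not survive it. All of the comparison theorems above require one space of sections that serves for all metrics.

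Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, and let $\theta$ be a smooth closed real $(1,1)$-form whose class is big. We write $\vol(\theta)$ for its volume, $P_\theta(\phi)$ for the largest $\theta$-psh function below $\phi\in C^0(X)$, and $\MA$ and $E$ for the normalized Monge-Amp\`ere measure and energy (see Section \ref{sec:prelim}). Suppose that $H_k$ is a space of dimension $d_k<+\infty$ of smooth sections of a Hermitian line bundle $L_k$. For $\phi\in C^0(X)$ and a positive Hermitian form $N$ on $H_k$, set
\[
\Hilb_k(\phi)(s)=\|s\|_{k\phi}^2:=\int_X|s|^2e^{-k\phi}\omega^n,\qquad
\FS_k(N):=\frac1k\log\sup_{s\in H_k\setminus\{0\}}\frac{|s|^2}{N(s)}.
\]
The Bergman function, the Bergman probability measure and the Donaldson functional are
\[
B_k(\phi):=\sup_{\|s\|_{k\phi}=1}|s|^2e^{-k\phi},\quad
\beta_k(\phi):=\frac{B_k(\phi)\,\omega^n}{d_k},\quad
\mathcal L_k(\phi):=-\frac{\log\det\Hilb_k(\phi)}{k\,d_k},
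\]
where the determinant is taken in any fixed basis. Our first main result is the following.

\begin{theorem}[Theorem \ref{thm:envelope} and Theorem \ref{thm:energy}]\label{thm:A}
Let $\theta$ be big. There exist smooth Hermitian line bundles $L_k$ with unitary connections $\nabla_k$, and finite-dimensional subspaces $H_k\subset C^\infty(X,L_k)$, such that the Chern forms and the dimensions satisfy
\[
\frac1k\,c_1(\nabla_k)\to\theta\ \text{ in } C^\infty(X),\qquad \frac{n!}{k^n}\,d_k\to\vol(\theta),
\]
and such that, for all $\phi,\psi\in C^0(X)$:

\noindent\textup{(i)} for every $A>0$ and all large $k$, we have $\|\nabla_k^{0,1}s\|_{k\phi}\le e^{-Ak}\|s\|_{k\phi}$ on $H_k$;

\noindent\textup{(ii)} $\FS_k(\Hilb_k(\phi))\to P_\theta(\phi)$ in capacity;

\noindent\textup{(iii)} $\beta_k(\phi)\to\MA(P_\theta(\phi))$ weakly;

\noindent\textup{(iv)} $\mathcal L_k(\phi)-\mathcal L_k(\psi)\to E(P_\theta(\phi))-E(P_\theta(\psi))$.
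\end{theorem}

The point is that $H_k$ does not depend on $\phi$ or $\psi$. When $\{\theta\}=c_1(L)$ and $H_k=H^0(X,L^k)$, the corresponding statements are those of \cite{Bou,Ber,BB}. To our knowledge, no such spaces were known for a general K\"ahler class.

Now take $\theta=\omega$, and let $\mathcal H$ be the space of smooth strictly $\omega$-psh functions. Two potentials $u_0,u_1\in\mathcal H$ are joined by a weak geodesic $(u_t)_{0\le t\le1}$. Let $\DHm(u_0,u_1)$ be the push-forward of $\MA(u_0)$ by $\dot u_0$. The $p$-th absolute moment of this measure is $d_p(u_0,u_1)^p$, where $d_p$ is the Mabuchi-Darvas distance.

Two positive Hermitian forms $N_0,N_1$ on $H_k$ have a common orthogonal basis $(s_i)$ with $N_0(s_i)=1$ and $N_1(s_i)=e^{-k\lambda_i}$. We set
\[
\sigma_k(N_0,N_1):=\frac1{d_k}\sum_i\delta_{\lambda_i},\qquad
d_{p,k}(N_0,N_1):=\Bigl(\frac1{d_k}\sum_i|\lambda_i|^p\Bigr)^{1/p}.
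\]
The geodesic $N_t$ joining them is diagonal in this basis, with $N_t(s_i)=e^{-kt\lambda_i}$.

\begin{theorem}[Theorem \ref{thm:spectrum} and Theorem \ref{thm:geodesic}]\label{thm:B}
Let $u_0,u_1\in\mathcal H$, and let $N_{k,t}$ be the geodesic from $\Hilb_k(u_0)$ to $\Hilb_k(u_1)$. Fix $1\le p<+\infty$. Then,

\noindent\textup{(i)} $\sigma_k(N_{k,0},N_{k,1})\to\DHm(u_0,u_1)$ weakly, and $d_{p,k}(N_{k,0},N_{k,1})\to d_p(u_0,u_1)$;

\noindent\textup{(ii)} for every $t\in[0,1]$, we have $\FS_k(N_{k,t})\to u_t$ in capacity and $d_{p,k}(N_{k,t},\Hilb_k(u_t))\to0$.
\end{theorem}

This is the analogue, for every K\"ahler class, of results of \cite{PS,Bern09,CS,Bern18,DLR}. It allows matrix inequalities to be transferred to $\mathcal H$. Here is one instance.

\begin{corollary}[Corollary \ref{cor:horn}]\label{cor:A}
Let $u_0,u_1,u_2\in\mathcal H$. There are Hermitian matrices $S_k,T_k$ of uniformly bounded norm such that the eigenvalue distributions of $S_k$, $T_k$ and $S_k+T_k$ converge to $\DHm(u_0,u_1)$, $\DHm(u_1,u_2)$ and $\DHm(u_0,u_2)$ respectively.
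\end{corollary}

The three measures therefore satisfy all of Horn's inequalities, in the continuous form of Bercovici-Li \cite{BL}. An inequality of Lidskii type was obtained earlier in \cite{DLR}.

To prove Theorem \ref{thm:A}, we move the $(0,2)$-part of the curvature into a set on which all of our sections are extremely small. The idea of localizing this part is due to Liu-Ma-Marinescu-Qin \cite{LMMQ}. They move it near a divisor, when a suitable divisor exists, in order to prove Morse inequalities. A general K\"ahler manifold has no divisors, and we use the following substitute.

\begin{proposition}[Proposition \ref{prop:stein}]\label{prop:A}
For every $M>0$ there exist a Stein open set $\Omega\subset X$ and $w\in\mathcal H$ with $\sup_Xw=0$ and $\{w\ge-M\}\subset\Omega$.
\end{proposition}

The set $X\setminus\Omega$ plays the role that Witt Nystr\"om \cite{WN} and McCleerey \cite{McC} proposed for the support of a plurisupported current (see also \cite{Tos}). We obtain it by lowering a potential on one coordinate ball at a time. The space $H_k$ is then cut out of the holomorphic sections over $\Omega$ by comparing two norms. From there on, our arguments follow \cite{Ber,BB}.

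The spaces $H_k$ are not canonical, and we obtain only leading order asymptotics, with no rate. Their sections vanish on a set of small capacity, so the convergence of potentials in Theorems \ref{thm:A} and \ref{thm:B} is not uniform on $X$. For a K\"ahler class it is uniform outside sets whose capacity tends to zero.

\medskip
\noindent\textbf{Organization.} Section \ref{sec:prelim} collects what we need on envelopes, approximating line bundles and $L^2$ estimates. In Section \ref{sec:stein} we prove Proposition \ref{prop:A}. In Section \ref{sec:spaces} we construct the spaces $H_k$ and prove Theorem \ref{thm:A}. Theorem \ref{thm:B} and Corollary \ref{cor:A} are proved in Section \ref{sec:geod}.

\section{Preliminary}\label{sec:prelim}

We use $dd^c=\frac{i}{2\pi}\partial\db$, and write $\alpha_u:=\alpha+dd^cu$ for a $(1,1)$-form $\alpha$. After scaling $\omega$, we assume that $-\omega\le\theta\le\omega$.

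\subsection{\textbf{Envelopes and the Monge-Amp\`ere energy}}

We use the following standard facts on the Monge-Amp\`ere capacity $\Capa$ (see \cite{GZ}). It dominates the measure $\omega^n$. We have $\Capa(w<-t)\le C/t$ for all $w\in\psh(X,\omega)$ with $\sup_Xw=0$. Every $\omega$-psh function is a decreasing limit of elements of $\mathcal H$, and such a sequence converges in capacity.

By \cite{Bou}, for every $\varepsilon>0$ there is a $\theta$-psh function $\rho\le0$, equal to $-\infty$ on a proper analytic subset and smooth elsewhere, such that
\begin{equation}\label{eq:fujita}
\theta_\rho\ge a\,\omega\ \text{ for some } a\in(0,1),\qquad \int_{\{\rho>-\infty\}}\theta_\rho^n\ge\vol(\theta)-\varepsilon.
\end{equation}
Let $V_\theta:=P_\theta(0)$. For $u\in\psh(X,\theta)$ with $u-V_\theta$ bounded, we use non-pluripolar products to define
\[
\MA(u):=\frac{\theta_u^n}{\vol(\theta)},\qquad
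E(u):=\frac{1}{(n+1)\vol(\theta)}\sum_{l=0}^n\int_X(u-V_\theta)\,\theta_u^l\wedge\theta_{V_\theta}^{n-l}.
\]
By \cite{BEGZ,BB}, $\MA(u)$ is a probability measure which is weakly continuous under uniform convergence of $u-V_\theta$, and $E(u')-E(u)\le\int_X(u'-u)\MA(u)$. For continuous $\phi$, the measure $\MA(P_\theta(\phi))$ is carried by $\{P_\theta(\phi)=\phi\}$. For smooth $\phi$, Di Nezza-Trapani \cite{DNT} proved that
\begin{equation}\label{eq:contact}
\vol(\theta)\MA(P_\theta(\phi))=\mathbf 1_{\{P_\theta(\phi)=\phi\}}\,\theta_\phi^n.
\end{equation}

\begin{lemma}[cf. {\cite[Theorem B]{BB}}]\label{lem:diff}
For $\phi,f\in C^0(X)$, the function $t\mapsto E(P_\theta(\phi+tf))$ is $C^1$, with derivative $\int_Xf\MA(P_\theta(\phi+tf))$.
\end{lemma}

\begin{proof}
Set $v_t:=P_\theta(\phi+tf)$. We have $v_t-v_s\le(t-s)f$ almost everywhere for $\MA(v_s)$. Using this also with $s$ and $t$ exchanged, we obtain
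\[
(t-s)\int_Xf\MA(v_t)\le E(v_t)-E(v_s)\le(t-s)\int_Xf\MA(v_s).
\]
Since $|v_t-v_s|\le|t-s|\sup|f|$, the measure $\MA(v_t)$ is continuous in $t$.
\end{proof}

\subsection{\textbf{Approximating line bundles and $L^2$ estimates}}

In this subsection, $\alpha$ is any smooth closed real $(1,1)$-form on $X$.

\begin{lemma}\label{lem:bundles}
There are smooth Hermitian line bundles $L_k$ on $X$, $k\ge1$, with the following property. Let $W'\Subset W\subset X$ be open sets with $H^2(W,\mathcal O)=0$. Then the $L_k$ carry unitary connections $\nabla_k$ such that $c_1(\nabla_k)$ has type $(1,1)$ on $W'$ and $c_1(\nabla_k)-k\alpha$ is bounded in $C^\infty(X)$.
\end{lemma}

\begin{proof}
Write $\{\alpha\}=\sum a_i\{\gamma_i\}$, with $a_i\in\mathbb R$ and finitely many closed real $2$-forms $\gamma_i$ of integral class. Let $a_{i,k}\in[0,1)$ be the fractional part of $ka_i$. The form $k\alpha-\sum a_{i,k}\gamma_i$ has integral class, so it is the Chern form of a unitary connection on a Hermitian line bundle $L_k$.

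The forms $\gamma_i^{0,2}$ are $\db$-closed, hence $\db$-exact on $W$. After cutting off, we get smooth $(0,1)$-forms $b_i$ on $X$ with $\db b_i=\gamma_i^{0,2}$ on $W'$. Then $\gamma_i':=\gamma_i-d(b_i+\bar b_i)$ has type $(1,1)$ on $W'$. Changing the connection by an imaginary $1$-form, we obtain $c_1(\nabla_k)=k\alpha-\sum a_{i,k}\gamma_i'$.
\end{proof}

Thus $\db=\nabla_k^{0,1}$ is a holomorphic structure on $L_k|_{W'}$, with Chern connection $\nabla_k$. Near each point of $W'$ there are holomorphic frames $e_k$ with
\begin{equation}\label{eq:frame}
|e_k|^2=e^{-k\varphi-r_k},\qquad dd^c\varphi=\alpha,\qquad (r_k)\text{ bounded in }C^\infty.
\end{equation}
The classical estimates for powers of a line bundle therefore remain valid, and we list those that we need. For $D\subset W'$ open, write $\|s\|_{k\phi,D}^2:=\int_D|s|^2e^{-k\phi}\omega^n$. Where $\phi$ is smooth, set $m_\phi:=\prod_i\max(\mu_i,0)$, the $\mu_i$ being the eigenvalues of $\alpha_\phi$ with respect to $\omega$.

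\begin{lemma}\label{lem:upper}
Let $F\subset D$ be compact and $s\in H^0(D,L_k)$. The following hold on $F$, with $o(1)$ uniform in $s$, in $\phi$ and in the point.

\noindent\textup{(i)} If $\phi$ lies in a compact subset of $C^0(X)$, then $|s|^2\le e^{k(\phi+o(1))}\|s\|_{k\phi,D}^2$.

\noindent\textup{(ii)} If $\phi$ lies in a bounded subset of $C^3(X)$, then $|s|^2e^{-k\phi}\le\frac{k^n}{n!}(m_\phi+o(1))\|s\|^2_{k\phi,D}$.
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:frame} and the submean inequality on balls of small fixed radius. Part (ii) is Berman's local Morse inequality \cite{Ber}. At $x\in F$, choose centered coordinates with $\omega=dd^c|z|^2$ and $\alpha_\phi=dd^c\sum\mu_i|z_i|^2$ at $x$. Multiplying $e_k$ by the exponential of a holomorphic quadratic polynomial, we arrange that
\begin{equation}\label{eq:gauss}
|e_k|^2e^{-k\phi}=\exp\Bigl(-k\sum\mu_i|z_i|^2+O(k|z|^3+|z|)\Bigr).
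\end{equation}
The submean inequality on $\{|z|\le R/\sqrt k\}$ gives (ii) with $m_\phi(x)$ replaced by $\pi^n/\int_{|z|\le R}e^{-\sum\mu_i|z_i|^2}$, the integral being taken for Lebesgue measure. As $R\to+\infty$, this quantity decreases to $m_\phi(x)$. By Dini's theorem, the convergence is uniform for bounded $\mu$.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $D\subset W'$ be Stein, $F\subset D$ compact and $\varepsilon>0$. There exist $C$ and $k_0$ such that the following hold for $k\ge k_0$ and every $\psi\in\psh(X,\alpha)$ with $\alpha_\psi\ge\varepsilon\omega$.

\noindent\textup{(i)} For every $\db$-closed $L_k$-valued $(0,1)$-form $\zeta$ on $D$ of finite norm, there is a section $\xi$ with $\db\xi=\zeta$ and $\|\xi\|_{k\psi,D}\le C\|\zeta\|_{k\psi,D}$.

\noindent\textup{(ii)} For every $x\in F$, there is $s\in H^0(D,L_k)$ with $\|s\|_{k\psi,D}\le1$ and $|s(x)|^2\ge C^{-1}e^{k\psi(x)}$.

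\noindent\textup{(iii)} If $\psi$ is fixed and smooth near $x\in D$, there is $s\in H^0(D,L_k)$ with $\|s\|_{k\psi,D}\le1$ and $|s(x)|^2e^{-k\psi(x)}\ge\frac{k^n}{n!}(m_\psi(x)-o(1))$.
\end{lemma}

\begin{proof}
On $D$ we have $c_1(\nabla_k)+k\,dd^c\psi\ge(k\varepsilon-C)\omega$. So (i) is H\"ormander's estimate on a Stein manifold, in the form of \cite{Dem82}.

For (ii) we argue as in \cite{Dem92}, and may assume that $\psi(x)$ is finite. The Ohsawa-Takegoshi theorem \cite{OT} gives a holomorphic section on a ball of fixed size about $x$, with bounded norm and with squared length $e^{k\psi(x)}$ at $x$. Cut it off and solve the $\db$-equation on $D$, adding to the weight $k\psi$ a cut-off of $n\log|z-x|^2$. This changes the curvature bound by a constant, and it forces the solution to vanish at $x$.

Part (iii) is Tian's peak section \cite{Tian}. Take the frame \eqref{eq:gauss} for $\psi$, and a cut-off function $\chi$ equal to $1$ near $x$ with small support. Then $\|\chi e_k\|^2_{k\psi,D}=(1+o(1))\,n!\,k^{-n}/m_\psi(x)$, while $\db(\chi e_k)$ has exponentially small norm. The correction given by (i) is holomorphic near $x$. It is exponentially small in norm, and so is its weighted value at $x$, by the submean inequality.
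\end{proof}

\section{Stein Open Sets with Small Complement}\label{sec:stein}

Fix a point $x_0\in X$.

\begin{definition}
A function $\kappa\in\mathcal H$ with $\kappa(x_0)<0$ is \emph{attainable} if, for every $\eta>0$, there exist a Stein open set $\Omega\subset X$ and a continuous $\omega$-psh function $\psi$ on $X$ such that
\[
\psi(x_0)\ge-\eta,\qquad\{\psi\ge\kappa+\eta\}\subset\Omega.
\]
\end{definition}

\begin{lemma}\label{lem:start}
Some negative constant is attainable.
\end{lemma}

\begin{proof}
We use the bump function of \cite[Proposition 2.1]{Tos}. On a small coordinate ball $B$ centered at $x_0$, the form $\omega$ has a potential $\varphi$ with $\varphi(x_0)=0$ and $\varphi\ge b|z|^2$ for some $b>0$. For small $c_0>0$, the set $\{\varphi\le c_0\}$ is compact in $B$. Take $\Omega=B$, and let $\psi=\max(-\varphi,-c_0)$ on $B$ and $\psi=-c_0$ elsewhere. Then $-c_0$ is attainable.
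\end{proof}

The main step is that attainability survives an arbitrary decrease within one ball.

\begin{lemma}\label{lem:step}
Let $\kappa$ be attainable, and let $\kappa'\in\mathcal H$ satisfy $\kappa'\le\kappa$. If $\Sigma:=\supp(\kappa-\kappa')$ lies in a coordinate ball $B$, then $\kappa'$ is attainable.
\end{lemma}

\begin{proof}
Fix $\eta>0$ with $\kappa(x_0)<-10\eta$, and let $(\Omega,\psi)$ be given by the definition. We shall construct a pair $(\Omega',\psi')$ for $\kappa'$, with $5\eta$ in place of $\eta$. Replacing $\psi$ by $(1-\varepsilon)\psi+\varepsilon\kappa$ for a small $\varepsilon>0$, we may assume that
\[
\omega_\psi\ge\varepsilon\omega_\kappa,\qquad\psi(x_0)\ge-2\eta,\qquad F:=\{\psi\ge\kappa+\eta\}\subset\Omega.
\]
The set $F$ is compact and contains $x_0$.

\textbf{Step 1.} We construct two holomorphic sections which nearly agree. The sets $\Omega$, $B$ and $\Omega\cap B$ are Stein, so the Mayer-Vietoris sequence gives $H^2(\Omega\cup B,\mathcal O)=0$. Choose a Stein open set $\Omega_1$ and a ball $B_1$ with $F\subset\Omega_1\Subset\Omega$ and $\Sigma\subset B_1\Subset B$. Lemma \ref{lem:bundles} with $\alpha=\omega$ makes $L_k$ holomorphic on $\Omega_1\cup B_1$, with Chern form $k\omega+O(1)$. In the rest of the proof $k$ is large, and constants do not depend on $k$.

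By Lemma \ref{lem:lower}(ii), there is $s\in H^0(\Omega_1,L_k)$ with
\begin{equation}\label{eq:peak}
\|s\|_{k\psi,\Omega_1}\le1,\qquad|s(x_0)|^2\ge e^{-3k\eta}.
\end{equation}
Since $\psi<\kappa+\eta$ off $F$, we have $\|s\|^2_{k\kappa,\Omega_1\setminus F}\le e^{k\eta}$. Fix $\chi\in C_c^\infty(\Omega_1)$ with $0\le\chi\le1$ and $\chi=1$ near $F$. By Lemma \ref{lem:lower}(i), we can solve $\db\xi=\db(\chi s)$ on $B_1$ with $\|\xi\|^2_{k\kappa,B_1}\le Ce^{k\eta}$. Set $f:=\chi s-\xi\in H^0(B_1,L_k)$. Consider the holomorphic sections
\[
s\ \text{ on }\Omega_1\setminus F,\qquad s-f=(1-\chi)s+\xi\ \text{ on }\Omega_1\cap B_1,\qquad f=-\xi\ \text{ on }B_1\setminus\supp\chi.
\]
Each has squared $k\kappa$-norm at most $Ce^{k\eta}$ on the indicated set. By Lemma \ref{lem:upper}(i), each satisfies
\begin{equation}\label{eq:small}
|\cdot|^2\le e^{k(\kappa+2\eta)}
\end{equation}
on any fixed compact subset of that set.

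\textbf{Step 2.} We glue the corresponding potentials. The open sets
\[
W_1:=\Omega_1\setminus\Sigma,\qquad W_2:=B_1,\qquad W_3:=X\setminus(\Sigma\cup\supp\chi)
\]
cover $X$, and their pairwise intersections avoid $\Sigma$. Put $\sigma_1=s$, $\sigma_2=f$ and $\sigma_3=0$. Independently of $k$, choose open sets $V_i\Subset U_i\Subset W_i$ such that the $V_i$ cover $X$, and functions $\tau_i\in C_c^\infty(U_i)$ with $0\le\tau_i\le1$ and $\tau_i=1$ on $V_i$. Since $\kappa=\kappa'$ off $\Sigma$, \eqref{eq:small} gives
\[
|\sigma_i-\sigma_l|^2\le e^{k(\kappa'+2\eta)}\quad\text{on }U_i\cap U_l.
\]
Define continuous functions on $U_i$ by
\[
v_i:=\max\Bigl(\frac1k\log|\sigma_i|^2,\ \kappa'+3\eta\Bigr).
\]
On $U_i\cap U_l$ we have $e^{kv_i/2}\le2e^{kv_l/2}$, hence $|v_i-v_l|\le2/k$. Moreover $\omega+dd^cv_i\ge-\frac Ck\omega$, and the $v_i$ are bounded independently of $k$ by Lemma \ref{lem:upper}(i). Set
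\[
\tilde\psi(x):=\max_{i:\,x\in U_i}\Bigl(v_i+\frac4k\tau_i\Bigr)(x),\qquad
g(x):=\max_{i:\,x\in U_i}\Bigl(\kappa'-v_i+\frac4k\tau_i\Bigr)(x).
\]
Near a point of $V_l\setminus\supp\tau_i$, the $l$-th term exceeds the $i$-th term in both maxima, wherever the latter is defined. So near each point, $\tilde\psi$ and $g$ are maxima of terms that are defined on a whole neighborhood. In particular both are continuous, and
\begin{equation}\label{eq:glue}
\omega+dd^c\tilde\psi\ge-\frac Ck\,\omega,\qquad|\tilde\psi+g-\kappa'|\le\frac{12}k.
\end{equation}

\textbf{Step 3.} We claim that $\Omega':=\{g<-4\eta\}$ is Stein. On $\Omega'\cap U_i$ we have $v_i>\kappa'+4\eta$. Thus $\sigma_i$ does not vanish there and $v_i=\frac1k\log|\sigma_i|^2$, so that
\[
dd^c\Bigl(\kappa'-v_i+\frac4k\tau_i\Bigr)=\omega_{\kappa'}+O(1/k)\ge\frac12\,\omega_{\kappa'}.
\]
Hence $g$ is strictly psh on $\Omega'$, and $-\log(-4\eta-g)$ is a continuous strictly psh exhaustion of $\Omega'$. The claim follows from Narasimhan's solution of the Levi problem \cite{Nar}.

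By \eqref{eq:glue}, $\psi':=(1+C/k)^{-1}\tilde\psi$ is $\omega$-psh and equals $\tilde\psi+O(1/k)$. Therefore $\{\psi'\ge\kappa'+5\eta\}\subset\Omega'$. Finally, $x_0\notin W_3$. If $x_0\in V_1$, then $v_1(x_0)\ge-3\eta$. If $x_0\in V_2$, then \eqref{eq:peak} and \eqref{eq:small} give $|f(x_0)|\ge e^{-3k\eta/2}-e^{-4k\eta}\ge e^{-2k\eta}$, so $v_2(x_0)\ge-4\eta$. In both cases $\psi'(x_0)\ge-5\eta$. Fixing one large $k$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:stein}
For every $M>0$ there exist a Stein open set $\Omega\subset X$ and $w\in\mathcal H$ with $\sup_Xw=0$ and $\{w\ge-M\}\subset\Omega$.
\end{proposition}

\begin{proof}
Let $\chi_1,\dots,\chi_m$ be a partition of unity, each member of which is supported in a coordinate ball. Choose $c>0$ such that $-c(\chi_1+\dots+\chi_l)\in\mathcal H$ for all $l\le m$. If a constant $-t$ is attainable, then $m$ applications of Lemma \ref{lem:step} show that $-t-c$ is attainable. As $c$ does not depend on $t$, Lemma \ref{lem:start} yields an attainable constant $-t$ with $t\ge M+4$.

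Take $(\Omega,\psi)$ for this constant and $\eta=1$. Since $\psi$ is continuous, there is $\psi_1\in\mathcal H$ with $|\psi_1-\psi|\le1$. Then $\sup_X\psi_1\ge-2$, while $\psi_1<-t+2$ off $\Omega$. So $w:=\psi_1-\sup_X\psi_1$ is as required.
\end{proof}

\section{Construction of the Quantizing Spaces}\label{sec:spaces}

From now on, $L_k$ denotes the bundles of Lemma \ref{lem:bundles} for $\alpha=\theta$, and $m_\phi$ is defined using $\theta$. We fix $C^l$ norms which dominate the sup norm.

\subsection{\textbf{Weights in a bounded set}}

\begin{proposition}\label{prop:stage}
Fix an integer $j\ge1$. There exist $T\ge j$, an open set $O$ with $\Capa(O)\le1/j$ and, for all large $k$, a unitary connection $\nabla_k$ on $L_k$ and a finite-dimensional space $H_k\subset C^\infty(X,L_k)$, such that
\begin{equation}\label{eq:dim}
\Bigl\|\frac1k\,c_1(\nabla_k)-\theta\Bigr\|_{C^j}\le\frac1j,\qquad
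\frac{n!}{k^n}\,d_k\ge\Bigl(1-\frac1j\Bigr)^n\Bigl(\vol(\theta)-\frac2j\Bigr)-\frac1j.
\end{equation}
Moreover, for all smooth $\phi$ with $\|\phi\|_{C^3}\le j$ and all $s\in H_k$ with $\|s\|_{k\phi}=1$:

\noindent\textup{(a)} $\|\nabla_k^{0,1}s\|_{k\phi}^2\le e^{-kT}$;

\noindent\textup{(b)} the function $U:=\max(\frac1k\log|s|^2,-2T)$ satisfies
\[
U\le\phi+\frac1j,\qquad\theta+dd^cU\ge-\Bigl(\frac1j+\mathbf 1_{\{U=-2T\}}\Bigr)\omega;
\]

\noindent\textup{(c)} $n!\,k^{-n}B_k(\phi)\le m_\phi+1/j$ on $X$;

\noindent\textup{(d)} $\FS_k(\Hilb_k(\phi))\ge P_\theta(\phi)-5/j$ on $X\setminus O$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We define $H_k$. Take $\rho$ and $a$ as in \eqref{eq:fujita}, with $\varepsilon=1/j$. The measure $\theta_\rho^n$ is finite and absolutely continuous on $\{\rho>-\infty\}$. We may therefore choose $T\ge j+3$ so large that, for every $w\in\mathcal H$ with $\sup_Xw=0$, the set $O:=\{\rho<-T\}\cup\{w<-T\}$ satisfies
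\begin{equation}\label{eq:O}
\Capa(O)\le\frac1j,\qquad\int_{X\setminus O}\theta_\rho^n\ge\vol(\theta)-\frac2j.
\end{equation}
Set $\delta:=1/(jT)$. Let $(\Omega,w)$ be given by Proposition \ref{prop:stein} for $M=20T/(a\delta)$, and put $v:=\frac12a\delta w$. Then
\[
v\le0,\qquad dd^cv\ge-\tfrac12a\delta\,\omega,\qquad\{v\ge-10T\}\subset\Omega,\qquad v\ge-\frac1j\ \text{ on }X\setminus O.
\]
Choose a Stein open set $D\Subset\Omega$ containing $\{v\ge-10T\}$, and $\chi\in C_c^\infty(D)$ with $0\le\chi\le1$ and $\chi=1$ on $\{v\ge-10T\}$. Let $\nabla_k$ be given by Lemma \ref{lem:bundles} for $D\Subset\Omega$. The first inequality in \eqref{eq:dim} holds for large $k$.

On the Hilbert space $\mathcal A_k$ of $L^2$ holomorphic sections of $L_k$ over $D$, consider the Hermitian forms
\[
Q(\sigma):=\int_D|\sigma|^2e^{-kv}\omega^n,\qquad R(\sigma):=\int_D|\chi\sigma|^2\omega^n.
\]
By Montel's theorem, $R$ is compact with respect to $Q$. Let $\tilde H_k$ be the sum of the eigenspaces of $R$ relative to $Q$ with eigenvalue at least $e^{-5kT}$. This space is finite-dimensional, and
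\begin{equation}\label{eq:split}
Q\le e^{5kT}R\ \text{ on }\tilde H_k,\qquad R\le e^{-5kT}Q\ \text{ on }\tilde H_k^\perp,
\end{equation}
where orthogonality refers to $Q$. We define $H_k:=\{\chi\sigma:\sigma\in\tilde H_k\}$. By \eqref{eq:split}, it is isomorphic to $\tilde H_k$. All of the $o(1)$ terms below are uniform for $\|\phi\|_{C^3}\le j$, and we use repeatedly that $|\phi|\le T$.

\textbf{Step 2.} We prove (a), (b) and (c). Let $s=\chi\sigma\in H_k$ with $\|s\|_{k\phi}=1$. Then $R(\sigma)\le e^{kT}$, so $Q(\sigma)\le e^{6kT}$. Lemma \ref{lem:upper}(i) gives $|\sigma|^2\le e^{k(v+6T+o(1))}$ on $\supp\chi$. Hence
\begin{equation}\label{eq:deep}
|\sigma|^2\le e^{k(-3T+o(1))}\quad\text{on }\supp\chi\cap\{v\le-9T\}.
\end{equation}
The form $\nabla_k^{0,1}s=\db\chi\otimes\sigma$ is supported in this set, which gives (a). Also, \eqref{eq:deep} shows that on $\{v\le-9T\}$ we have $U=-2T$ and $|s|^2e^{-k\phi}\le e^{-kT}$. As $\theta\ge-\omega$, the inequalities in (b) and (c) hold on $\{v<-9T\}$.

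On the open set $\{v>-10T\}$, the section $s$ is holomorphic. Lemma \ref{lem:upper} applied on this set gives (c) and $U\le\phi+1/j$ on $\{v\ge-9T\}$. Off the zeros of $s$ in $\{v>-10T\}$, the function $h=\frac1k\log|s|^2$ is smooth and satisfies $dd^ch\ge-\theta-\omega/j$. Approximate $\max(\cdot,-2T)$ by smooth convex increasing functions which are constant on $(-\infty,-2T]$, and compose them with $h$. In the limit we find
\[
dd^cU\ge-\mathbf 1_{\{U>-2T\}}(\theta+\omega/j).
\]
Together with $\theta\ge-\omega$, this completes the proof of (b).

\textbf{Step 3.} We prove (d). Set $\psi:=(1-\delta)P_\theta(\phi)+\delta\rho+v$. Then
\[
\theta_\psi\ge\tfrac12a\delta\,\omega,\qquad\psi\le\phi+\frac1j,\qquad\psi\le v+T.
\]
Let $x\notin O$. Since $\rho-T\le P_\theta(\phi)\le T$, we have $\psi(x)\ge P_\theta(\phi)(x)-3/j\ge-3T$. Lemma \ref{lem:lower}(ii) gives $\sigma\in\mathcal A_k$ with $\|\sigma\|_{k\psi,D}\le1$ and $|\sigma(x)|^2\ge C^{-1}e^{k\psi(x)}$, where $C$ does not depend on $k$, $x$ or $\phi$. In particular,
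\[
Q(\sigma)\le e^{kT},\qquad\|\chi\sigma\|^2_{k\phi}\le e^{k/j}.
\]
Write $\sigma=\sigma'+\sigma''$, with $\sigma'\in\tilde H_k$ and $\sigma''\in\tilde H_k^\perp$. By \eqref{eq:split}, $R(\sigma'')\le e^{-4kT}$. Thus $\|\chi\sigma''\|_{k\phi}\le1$, and Lemma \ref{lem:upper}(i) gives $|\sigma''(x)|^2\le e^{k(-4T+o(1))}$. Consequently, $s:=\chi\sigma'\in H_k$ satisfies
\[
\|s\|_{k\phi}^2\le4e^{k/j},\qquad|s(x)|^2\ge(4C)^{-1}e^{k\psi(x)}.
\]
This implies (d).

\textbf{Step 4.} It remains to bound $d_k$ from below. Now take $\psi:=\rho+v$, so that $\theta_\psi\ge(1-\delta)\theta_\rho$. Let $\mathcal A_k'\subset\mathcal A_k$ be the Hilbert space on which $Q':=\|\cdot\|_{k\psi,D}^2$ is finite. Let $H_k'$ be the sum of the eigenspaces of $R$ relative to $Q'$ with eigenvalue at least $e^{-5kT}$. Since $Q\le Q'$, the min-max principle gives $d_k\ge\dim H_k'$.

Let $b_k:=\sum_i|\sigma_i|^2e^{-k\psi}$, for a $Q'$-orthonormal basis $(\sigma_i)$ of $H_k'$. Then $\dim H_k'=\int_Db_k\,\omega^n$, and $b_k$ is the Bergman function of $\mathcal A_k'$ minus that of the $Q'$-orthogonal complement of $H_k'$. Fix $x\notin O$, so that $\psi$ is smooth near $x$ and $\psi(x)\ge-T-1$. A unit vector $\sigma$ of this complement has $R(\sigma)\le e^{-5kT}$, hence $|\sigma(x)|^2e^{-k\psi(x)}\le e^{k(-4T+1+o(1))}$. Lemma \ref{lem:lower}(iii) therefore gives $\liminf n!\,k^{-n}b_k(x)\ge m_\psi(x)$. By Fatou's lemma,
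\[
\liminf_{k\to+\infty}\frac{n!}{k^n}\,d_k\ge\int_{X\setminus O}\theta_\psi^n\ge(1-\delta)^n\int_{X\setminus O}\theta_\rho^n.
\]
We conclude by \eqref{eq:O}.
\end{proof}

\subsection{\textbf{Asymptotics for all continuous weights}}

Choose $k_1<k_2<\cdots$ such that Proposition \ref{prop:stage} for the index $j$ holds when $k\ge k_j$. For $k_j\le k<k_{j+1}$, set $j(k):=j$, and let $\nabla_k$, $H_k$, $T(k)$ and $O_k$ be the objects given by that index. These are the objects of Theorem \ref{thm:A}. Clearly $\frac1kc_1(\nabla_k)\to\theta$ smoothly, $T(k)\to+\infty$ and $\Capa(O_k)\to0$.

The maps $P_\theta$, $E\circ P_\theta$, $\FS_k\circ\Hilb_k$ and $\mathcal L_k$ are increasing and commute with the addition of constants. They are therefore $1$-Lipschitz for the sup norm, which lets us pass from smooth to continuous weights.

\begin{theorem}\label{thm:envelope}
Let $\phi\in C^0(X)$ and $\Phi_k:=\FS_k(\Hilb_k(\phi))$. Then Theorem \ref{thm:A}\textup{(i)} holds. For every $g\in C^0(X)$ with $g\ge P_\theta(\phi)$, we have, uniformly,
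\begin{equation}\label{eq:twosided}
\Phi_k\le g+o(1)\ \text{ on }X,\qquad\Phi_k\ge P_\theta(\phi)-o(1)\ \text{ on }X\setminus O_k.
\end{equation}
In particular, $\Phi_k$ converges to $P_\theta(\phi)$ in capacity.
\end{theorem}

\begin{proof}
The first assertion follows from Proposition \ref{prop:stage}(a) for the zero weight, because $T(k)\to+\infty$. For \eqref{eq:twosided} we may assume that $\phi$ is smooth. The lower bound is then Proposition \ref{prop:stage}(d).

For the upper bound, take any $s_k\in H_k$ with $\|s_k\|_{k\phi}=1$, and let $U_k$ be the function in Proposition \ref{prop:stage}(b). It suffices to show that $\limsup_k\sup_X(U_k-g)\le0$. The $U_k$ are $2\omega$-psh and uniformly bounded above. After passing to a subsequence, either they tend uniformly to $-\infty$, and we are done, or they converge in $L^1$ to a quasi-psh function $U\le\phi$. In the second case, the volume of $\{U_k=-2T(k)\}$ tends to zero, so (b) gives $\theta+dd^cU\ge0$. Hence $U\le P_\theta(\phi)\le g$, and Hartogs' lemma gives the desired bound.

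Finally, $P_\theta(\phi)$ is $\omega$-psh, so it is a limit in capacity of smooth functions $g\ge P_\theta(\phi)$. The last assertion thus follows from \eqref{eq:twosided}.
\end{proof}

\begin{theorem}\label{thm:energy}
We have $n!\,k^{-n}d_k\to\vol(\theta)$. For all $\phi,\psi\in C^0(X)$,
\[
\beta_k(\phi)\to\MA(P_\theta(\phi)),\qquad\mathcal L_k(\phi)-\mathcal L_k(\psi)\to E(P_\theta(\phi))-E(P_\theta(\psi)).
\]
\end{theorem}

\begin{proof}
We follow the scheme of \cite{Ber,BB}. Suppose first that $\phi$ is smooth. If $P_\theta(\phi)(x)<\phi(x)$, there is a continuous $g\ge P_\theta(\phi)$ with $g(x)<\phi(x)$. Then \eqref{eq:twosided} shows that $B_k(\phi)(x)=e^{k(\Phi_k-\phi)(x)}\to0$. Let $f\ge0$ be continuous. By Proposition \ref{prop:stage}(c) and Fatou's lemma,
\[
\limsup_{k\to+\infty}\frac{n!}{k^n}\int_Xf\,B_k(\phi)\,\omega^n\le\int_{\{P_\theta(\phi)=\phi\}}f\,m_\phi\,\omega^n\le\vol(\theta)\int_Xf\MA(P_\theta(\phi)).
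\]
The last inequality follows from \eqref{eq:contact}, since $m_\phi\omega^n$ equals either $\theta_\phi^n$ or $0$ at each point. Taking $f=1$ and using \eqref{eq:dim}, we obtain the asymptotics of $d_k$. It follows that every weak limit of $\beta_k(\phi)$ is a probability measure dominated by $\MA(P_\theta(\phi))$, hence equal to it.

Differentiating the determinant gives $\frac{d}{dt}\mathcal L_k(\psi+tf)=\int_Xf\,\beta_k(\psi+tf)$. For smooth $\phi$ and $\psi$, take $f=\phi-\psi$ and integrate over $t\in[0,1]$. Dominated convergence and Lemma \ref{lem:diff} give the limit of $\mathcal L_k(\phi)-\mathcal L_k(\psi)$. The Lipschitz property extends it to continuous weights.

Now let $\phi$ and $f$ be continuous. In a basis $(s_i)$ of $H_k$,
\[
\det\Hilb_k(\phi)=\frac1{d_k!}\int_{X^{d_k}}|\det(s_i(x_l))|^2e^{-k\sum_l\phi(x_l)}\prod_l\omega^n(x_l).
\]
By H\"older's inequality, the functions $t\mapsto\mathcal L_k(\phi+tf)-\mathcal L_k(\phi)$ are concave. They converge pointwise to a function which is differentiable by Lemma \ref{lem:diff}. Their derivatives at $0$ therefore converge, which means that $\int_Xf\,\beta_k(\phi)\to\int_Xf\MA(P_\theta(\phi))$.
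\end{proof}

\section{Quantization of the Space of K\"ahler Potentials}\label{sec:geod}

In this section $\theta=\omega$. Fix $u_0,u_1\in\mathcal H$, and set
\[
M:=\sup_X|u_0-u_1|,\qquad\phi_\tau:=\min(u_0,u_1-\tau)\quad(\tau\in\mathbb R).
\]
By \cite{Chen}, the weak geodesic $u_t$ is $C^1$ on $[0,1]\times X$. It is convex in $t$ with $|\dot u_t|\le M$, and $E(u_t)$ is affine in $t$. By \cite{DR}, $P_\omega(\phi_\tau)=\min_{t\in[0,1]}(u_t-t\tau)$. This rooftop envelope is therefore continuous, and Legendre duality gives
\begin{equation}\label{eq:legendre}
u_t=\max_{|\tau|\le M}\bigl(P_\omega(\phi_\tau)+t\tau\bigr).
\end{equation}
Darvas \cite{Dar} proved that $d_p(u_0,u_1)^p=\int_X|\dot u_0|^p\MA(u_0)$ and that $d_1(u_0,u_1)=E(u_0)+E(u_1)-2E(P_\omega(\phi_0))$. Applied to the pair $(u_0,u_1-\tau)$, whose geodesic is $u_t-t\tau$, these formulas give
\begin{equation}\label{eq:d1}
\int_{\mathbb R}|\lambda-\tau|\,d\DHm(u_0,u_1)(\lambda)=E(u_0)+E(u_1)-\tau-2E(P_\omega(\phi_\tau)).
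\end{equation}

Let $N_t=N_{k,t}$ be the geodesic from $\Hilb_k(u_0)$ to $\Hilb_k(u_1)$, with $(s_i)$ and $(\lambda_i)$ as in the introduction. Then $|\lambda_i|\le M$. Comparing the sum of two weights with their maximum, we see that
\begin{equation}\label{eq:sum}
\Hilb_k(\phi_\tau)\le N_0+e^{k\tau}N_1\le2\Hilb_k(\phi_\tau).
\end{equation}

\subsection{\textbf{Relative spectra}}

We recover the spectrum from determinants by the truncation method of Chen-Maclean \cite{CM}.

\begin{theorem}\label{thm:spectrum}
The measures $\sigma_k(N_0,N_1)$ converge weakly to $\DHm(u_0,u_1)$. In particular, $d_{p,k}(N_0,N_1)\to d_p(u_0,u_1)$ for $1\le p<+\infty$.
\end{theorem}

\begin{proof}
The form $N_0+e^{k\tau}N_1$ is diagonal, with entries $1+e^{k(\tau-\lambda_i)}$. By \eqref{eq:sum},
\[
\mathcal L_k(u_0)-\mathcal L_k(\phi_\tau)=\frac1{d_k}\sum_i\max(\tau-\lambda_i,0)+O(1/k).
\]
We also have $\mathcal L_k(u_1)-\mathcal L_k(u_0)=\frac1{d_k}\sum_i\lambda_i$. Since $|\lambda-\tau|=\lambda-\tau+2\max(\tau-\lambda,0)$, it follows that
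\[
\frac1{d_k}\sum_i|\lambda_i-\tau|=\mathcal L_k(u_0)+\mathcal L_k(u_1)-\tau-2\mathcal L_k(\phi_\tau)+O(1/k).
\]
By Theorem \ref{thm:energy}, this converges to \eqref{eq:d1}. All of the measures are supported in $[-M,M]$, and the functions $|\lambda-\tau|$, $\tau\in\mathbb R$, span a dense subspace of $C^0([-M,M])$. The theorem follows.
\end{proof}

\begin{corollary}\label{cor:horn}
Let $u_0,u_1,u_2\in\mathcal H$. There are Hermitian matrices $S_k,T_k$ of uniformly bounded norm such that the eigenvalue distributions of $S_k$, $T_k$ and $S_k+T_k$ converge to $\DHm(u_0,u_1)$, $\DHm(u_1,u_2)$ and $\DHm(u_0,u_2)$ respectively.
\end{corollary}

\begin{proof}
We use Klyachko's theorem \cite{Kly}: for $g_1,g_2\in GL_d(\mathbb C)$, there are Hermitian matrices $S,T$ such that the eigenvalues of $S$, $T$ and $S+T$ are the logarithms of the singular values of $g_1$, $g_2$ and $g_2g_1$ respectively. Choose an orthonormal basis of $H_k$ for each $\Hilb_k(u_l)$. Let $g_l$ be the matrix of the identity map from $(H_k,\Hilb_k(u_{l-1}))$ to $(H_k,\Hilb_k(u_l))$. The singular values of $g_1$ are the numbers $e^{-k\lambda_i/2}$, and similarly for $g_2$ and $g_2g_1$. Multiply $S$ and $T$ by $-2/k$, and apply Theorem \ref{thm:spectrum} to the three pairs.
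\end{proof}

\subsection{\textbf{Bergman geodesics}}

\begin{theorem}\label{thm:geodesic}
Uniformly in $t\in[0,1]$, we have
\[
\FS_k(N_t)\le u_t+o(1)\ \text{ on }X,\qquad\FS_k(N_t)\ge u_t-o(1)\ \text{ on }X\setminus O_k.
\]
Moreover, $d_{p,k}(N_t,\Hilb_k(u_t))\to0$ for every $t$ and every $1\le p<+\infty$.
\end{theorem}

\begin{proof}
Since $P_\omega(\phi_\tau)$ is continuous, we may apply \eqref{eq:twosided} to $\phi_\tau$ with $g=P_\omega(\phi_\tau)$. Both sides are $1$-Lipschitz in $\tau$, so these estimates are uniform for $|\tau|\le M$.

By \eqref{eq:sum}, $\Hilb_k(\phi_{\lambda_i})(s_i)\le2$. Hence \eqref{eq:twosided} and \eqref{eq:legendre} give
\[
\frac1k\log|s_i|^2+t\lambda_i\le P_\omega(\phi_{\lambda_i})+t\lambda_i+o(1)\le u_t+o(1).
\]
As $\FS_k(N_t)=\frac1k\log\sum_ie^{kt\lambda_i}|s_i|^2$ and $d_k=O(k^n)$, the upper bound follows.

Next, $e^{kt(\tau-\lambda)}\le1+e^{k(\tau-\lambda)}$ for all $\lambda$ and $\tau$. Together with \eqref{eq:sum}, this gives $N_t\le2e^{-kt\tau}\Hilb_k(\phi_\tau)$. Thus, on $X\setminus O_k$,
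\[
\FS_k(N_t)\ge P_\omega(\phi_\tau)+t\tau-o(1).
\]
Taking the maximum over $|\tau|\le M$ yields the lower bound.

Finally, let $\lambda_i'$ be the numbers that define $\sigma_k(N_t,\Hilb_k(u_t))$. Both forms lie between $e^{-kM}N_0$ and $e^{kM}N_0$, so $|\lambda_i'|\le2M$. Integrating the bound $|s|^2\le e^{k(u_t+o(1))}N_t(s)$ gives $\Hilb_k(u_t)\le e^{o(k)}N_t$, that is, $\min_i\lambda_i'\ge-o(1)$. On the other hand,
\[
\frac1{d_k}\sum_i\lambda_i'=\mathcal L_k(u_t)-(1-t)\mathcal L_k(u_0)-t\mathcal L_k(u_1)\to0,
\]
by Theorem \ref{thm:energy} and because $E(u_t)$ is affine. Therefore $\frac1{d_k}\sum_i|\lambda_i'|\to0$. Since the $\lambda_i'$ are uniformly bounded, the same holds for their $p$-th powers.
\end{proof}

\begin{thebibliography}{LMMQ26}

\bibitem[BB10]{BB} R.~Berman and S.~Boucksom. Growth of balls of holomorphic sections and energy at equilibrium. \emph{Invent. Math.}, 181:337--394, 2010.

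\bibitem[BEGZ10]{BEGZ} S.~Boucksom, P.~Eyssidieux, V.~Guedj, and A.~Zeriahi. Monge-Amp\`ere equations in big cohomology classes. \emph{Acta Math.}, 205:199--262, 2010.

\bibitem[Ber09]{Ber} R.~Berman. Bergman kernels and equilibrium measures for line bundles over projective manifolds. \emph{Amer. J. Math.}, 131:1485--1524, 2009.

\bibitem[BL06]{BL} H.~Bercovici and W.~S. Li. Eigenvalue inequalities in an embeddable factor. \emph{Proc. Amer. Math. Soc.}, 134:75--80, 2006.

\bibitem[Bn09]{Bern09} B.~Berndtsson. Positivity of direct image bundles and convexity on the space of K\"ahler metrics. \emph{J. Differential Geom.}, 81:457--482, 2009.

\bibitem[Bn18]{Bern18} B.~Berndtsson. Probability measures associated to geodesics in the space of K\"ahler metrics. In \emph{Algebraic and analytic microlocal analysis}. Springer, 2018.

\bibitem[Bou02]{Bou} S.~Boucksom. On the volume of a line bundle. \emph{Internat. J. Math.}, 13:1043--1063, 2002.

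\bibitem[Che00]{Chen} X.~X. Chen. The space of K\"ahler metrics. \emph{J. Differential Geom.}, 56:189--234, 2000.

\bibitem[CM15]{CM} H.~Chen and C.~Maclean. Distribution of logarithmic spectra of the equilibrium energy. \emph{Manuscripta Math.}, 146:365--394, 2015.

\bibitem[CS12]{CS} X.~X. Chen and S.~Sun. Space of K\"ahler metrics (V): K\"ahler quantization. In \emph{Metric and differential geometry}, Progr. Math. 297. Birkh\"auser, 2012.

\bibitem[Dar15]{Dar} T.~Darvas. The Mabuchi geometry of finite energy classes. \emph{Adv. Math.}, 285:182--219, 2015.

\bibitem[Dem82]{Dem82} J.-P. Demailly. Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 15:457--511, 1982.

\bibitem[Dem92]{Dem92} J.-P. Demailly. Regularization of closed positive currents and intersection theory. \emph{J. Algebraic Geom.}, 1:361--409, 1992.

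\bibitem[Dem10]{Dem10} J.-P. Demailly. Holomorphic Morse inequalities and asymptotic cohomology groups: a tribute to Bernhard Riemann. \emph{Milan J. Math.}, 78:265--277, 2010.

\bibitem[DLR20]{DLR} T.~Darvas, C.~H. Lu, and Y.~A. Rubinstein. Quantization in geometric pluripotential theory. \emph{Comm. Pure Appl. Math.}, 73:1100--1138, 2020.

\bibitem[DNT21]{DNT} E.~Di~Nezza and S.~Trapani. Monge-Amp\`ere measures on contact sets. \emph{Math. Res. Lett.}, 28:1337--1352, 2021.

\bibitem[Don01]{Don} S.~K. Donaldson. Scalar curvature and projective embeddings, I. \emph{J. Differential Geom.}, 59:479--522, 2001.

\bibitem[DR16]{DR} T.~Darvas and Y.~A. Rubinstein. Kiselman's principle, the Dirichlet problem for the Monge-Amp\`ere equation, and rooftop obstacle problems. \emph{J. Math. Soc. Japan}, 68:773--796, 2016.

\bibitem[GZ17]{GZ} V.~Guedj and A.~Zeriahi. \emph{Degenerate complex Monge-Amp\`ere equations}. EMS Tracts in Mathematics 26, 2017.

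\bibitem[Kly00]{Kly} A.~A. Klyachko. Random walks on symmetric spaces and inequalities for matrix spectra. \emph{Linear Algebra Appl.}, 319:37--59, 2000.

\bibitem[Lae02]{Lae} L.~Laeng. \emph{Estimations spectrales asymptotiques en g\'eom\'etrie hermitienne}. PhD thesis, Universit\'e Joseph Fourier, Grenoble, 2002.

\bibitem[LMMQ26]{LMMQ} B.~Liu, X.~Ma, G.~Marinescu, and X.~Qin. Strong transcendental holomorphic Morse inequality on compact K\"ahler manifolds. Preprint, arXiv:2612.11167, 2026.

\bibitem[McC21]{McC} N.~McCleerey. Plurisupported currents on compact K\"ahler manifolds. Preprint, 2021.

\bibitem[Nar62]{Nar} R.~Narasimhan. The Levi problem for complex spaces II. \emph{Math. Ann.}, 146:195--216, 1962.

\bibitem[OT87]{OT} T.~Ohsawa and K.~Takegoshi. On the extension of $L^2$ holomorphic functions. \emph{Math. Z.}, 195:197--204, 1987.

\bibitem[Pop13]{Pop} D.~Popovici. Transcendental K\"ahler cohomology classes. \emph{Publ. Res. Inst. Math. Sci.}, 49:313--360, 2013.

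\bibitem[PS06]{PS} D.~H. Phong and J.~Sturm. The Monge-Amp\`ere operator and geodesics in the space of K\"ahler potentials. \emph{Invent. Math.}, 166:125--149, 2006.

\bibitem[Tia90]{Tian} G.~Tian. On a set of polarized K\"ahler metrics on algebraic manifolds. \emph{J. Differential Geom.}, 32:99--130, 1990.

\bibitem[Tos26]{Tos} V.~Tosatti. Transcendental Morse inequality on K\"ahler manifolds. Preprint, arXiv:2608.30153, 2026.

\bibitem[Voi04]{Voi} C.~Voisin. On the homotopy types of compact K\"ahler and complex projective manifolds. \emph{Invent. Math.}, 157:329--343, 2004.

\bibitem[WN19]{WN} D.~Witt~Nystr\"om. Duality between the pseudoeffective and the movable cone on a projective manifold. With an appendix by S.~Boucksom. \emph{J. Amer. Math. Soc.}, 32:675--689, 2019.

\end{thebibliography}

\end{document}
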